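\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\qed}{\hfill$\square$\medskip}
\numberwithin{equation}{section}

\begin{document}

\title{Finite-time loss of the Rayleigh-Taylor condition for\\ water waves over a bottom and for liquid drops}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The free boundary Euler equations are solved under the Rayleigh-Taylor sign condition. We prove that this condition is lost in finite time for an open set of smooth data. This happens in every dimension, for irrotational gravity waves over any periodic bottom that is not flat, and for drops with smooth vorticity. The solution is smooth and embedded up to and including the time of the loss. For generic data in this open set it has no $W^{3,\infty}$ continuation.
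\end{abstract}

\section{Introduction}

An ideal fluid of unit density, bounded by vacuum and without surface tension, obeys
\begin{equation}\label{euler}
u_t+u\cdot\nabla u=-\nabla p-ge_d,\qquad \dv u=0\qquad\text{in }\Omega(t).
\end{equation}
The free surface is carried by the flow, and $p=0$ on it. We consider two configurations in dimension $d\geq2$, and write $x=(x',x_d)$.

\emph{The ocean.} Here $g>0$, and $\Omega(t)\subset\T^{d-1}\times\R$ lies between a fixed smooth bottom $x_d=b(x')$ and a smooth graph above it. The velocity is tangent to the bottom and is the gradient of a periodic potential. This is the classical water wave problem with topography.

\emph{The drop.} Here $\Omega(t)\subset\R^d$ is bounded and connected, its whole boundary is smooth and free, and the vorticity is arbitrary. Gravity disappears in a falling frame, so we set $g=0$.

Short surface waves of wave number $k$ have frequency $\sqrt{\si k}$, where
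$$\si=-\nabla p\cdot n$$
and $n$ is the outer unit normal. The Rayleigh-Taylor condition, also called the Taylor sign condition, is $\si>0$. It is automatic for irrotational waves in infinite depth \cite{Wu} and over a flat bottom \cite{La05}. With vorticity, or over a general bottom, it is a hypothesis of the local existence theorems \cite{Li,CS,IPTT,La13,ABZ}. Ill-posedness near particular solutions that violate it is shown in \cite{Eb,Hao}. The continuation criteria of \cite{WZZZ,Gi,IPTT} assume that it persists. It is therefore natural to ask whether the evolution can destroy the condition, and whether this ends the life of the solution.

For the Muskat problem, Castro, C\'ordoba, Fefferman, Gancedo and L\'opez-Fern\'andez \cite{CCFGL} showed that the corresponding condition is lost for an open set of Sobolev data. Their solutions become analytic instantly, which has no counterpart for \eqref{euler}. Su \cite[Question 1]{Su} posed the question for water waves. He answered it in two dimensions for deep water with a pair of point vortices, for an open set of Gevrey-2 data, and remarked that concentrated patches can be treated as well. In that class the Cauchy problem is solvable whatever the sign of $\si$, and his solutions pass into the unstable regime. The pressure also changes sign for some explicit rotating ellipsoids (see \cite{Si} and Section \ref{sph}). To our knowledge, loss of the condition was not known for any open set of $C^\infty$ or Sobolev data, nor for any irrotational water wave, and it was not known to obstruct continuation. In the known singularities of \eqref{euler}, such as the splash \cite{splash,CS2} or the collapse of a cavity \cite{LY}, the geometry or some norm degenerates.

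We call a smooth state of the fluid \emph{stable} if $\si>0$. We call it \emph{critical} if $\si\geq0$, $\si$ vanishes somewhere, and the material derivative $\dot\si$ is negative at every zero of $\si$. Let $\U$ be the set of initial states with the following property: for some $0<T<\infty$ there is a solution that is $C^\infty$ on the closed interval $[0,T]$, stable for $t<T$ and critical at $t=T$. In particular the surface is embedded at time $T$, and in the ocean it is still a graph. States carry the $C^\infty$ topology described in Section \ref{eqs}. Our results are the following.

\begin{thm}\label{main1}
In both configurations $\U$ is open, even for the $H^{d+9}$ distance, and $T$ is continuous on $\U$. Moreover:
\begin{enumerate}
\item For the ocean, $\U$ is nonempty if and only if the bottom is not flat.
\item For the drop, let $(\Omega,u_0)$ be any stable state and let $\ep>0$. There is a velocity $u$ with $u-u_0\in C_c^\infty(\Omega)$ and $\|u-u_0\|_{L^2}<\ep$ such that $(\Omega,u)\in\U$ and $T<\ep$.
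\end{enumerate}
\end{thm}

Every smooth bounded connected domain carries a stable velocity. For example, $u_0=(x_1,-x_2,0,\dots,0)$ gives $-\Delta p=2$, and Hopf's lemma applies.

\begin{thm}\label{main2}
In both configurations, for all data in a dense $G_\delta$ subset of $\U$, the solution cannot be extended to any interval $[0,T+\delta)$, $\delta>0$, with Lagrangian velocity bounded in $W^{3,\infty}$.
\end{thm}

These solutions end at a time when all their derivatives are bounded and the surface does not touch itself. Hence the hypothesis on $\si$ cannot be removed from the continuation criteria.

The plan of the proof of Theorem \ref{main1} is that of \cite{CCFGL}. One builds a state exactly at the threshold, using the nonlocality of the equation to force the sign of $\dot\si$. One proves estimates that survive until $\si$ vanishes, and then one perturbs.

Section 2 contains the equations and an explicit example. In Section 3 we prove energy estimates that need no positive lower bound for $\si$. The inequality $\dot\si\leq C\si$ takes over the role that analyticity has in \cite{CCFGL}, as in the theory of weakly hyperbolic equations \cite{Ol}. The Lagrangian energies come from \cite{CL,CS}, and we use Alinhac's good unknown \cite{Al} as in \cite{GW}. In Section 4 we deduce that $\U$ is open and contains every stable state near a critical one. Critical states are constructed in Section 5.

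In Section 6 we show that, after time $T$, two solutions that differ by a bump of width $1/k$ separate by a factor $\exp(ck^{1/3})$. This is the Airy rate familiar from the onset of instability in first-order systems \cite{LNT}; see also \cite{Me}. We obtain it by logarithmic convexity, a method that goes back to \cite{AN}. Baire's theorem then gives Theorem \ref{main2}.

\begin{rem}
Theorem \ref{main2} does not hold for all data in $\U$, as the example in Section \ref{sph} shows. We make no claim about continuations rougher than $W^{3,\infty}$.
\end{rem}

\begin{rem}
The data of Section 5 start close to the threshold. For three-dimensional drops, Corollary \ref{ball} gives data with almost constant initial $\si$ and arbitrarily small vorticity.
\end{rem}

\section{The Lagrangian equations and an explicit example}

\subsection{The equations and the space of states}\label{eqs}

We fix a domain $D$ of labels $y$. For the drop, $D$ is smooth, bounded and connected, $\Gamma=\pa D$ and $\Sigma=\emptyset$. For the ocean, $D=\{b(y')<y_d<b(y')+1\}$, with top $\Gamma$ and bottom $\Sigma$, and we put $h(x)=x_d-b(x')$.

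Let $\eta$ be the flow map, $v=u\circ\eta$, $q=p\circ\eta$ and $J=\det\pa\eta$. Norms of $\eta$ mean norms of $\eta-y$. In Lagrangian formulas $\pa$ is a derivative in $y$, while $\nabla$, $\dv$, $\Delta$, $n$ and $dS$ are the Eulerian objects pulled back by $\eta$. Thus $\nabla f=(\pa\eta)^{-T}\pa f$. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the product and norm of $L^2(D,J\,dy)$, and $\|\cdot\|_m$ for the norm of $H^m(D)$. The equations become
\begin{equation}\label{lag}
\eta_t=v,\qquad v_t+\nabla q=-ge_d,\qquad \dv v=0,\qquad q|_\Gamma=0,\qquad h(\eta)|_\Sigma=0 .
\end{equation}
They imply that $J$ is constant in time and that $\pa_t(v\cdot d\eta)$ is an exact form. In particular
$$\omega_{ij}=\pa_iv\cdot\pa_j\eta-\pa_jv\cdot\pa_i\eta$$
is constant in time, and potential flows stay potential.

A \emph{state} is a pair $(\eta,v)\in C^\infty(\overline D)$ such that $\eta$ is an orientation-preserving embedding, $\eta(\Sigma)=\Sigma$, and $(\eta(D),v\circ\eta^{-1})$ is an ocean or a drop as in Section 1, with divergence-free velocity. The states form a relatively open subset of a closed subset of a Fr\'echet space. So every open set of states is a Baire space.

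The pressure is determined by
\begin{equation}\label{press}
-\Delta q=\tr(\nabla v)^2,\qquad q|_\Gamma=0,\qquad \nabla h\cdot\nabla q|_\Sigma=-g-\nabla^2b(v',v'),
\end{equation}
where the derivatives of $h$ and $b$ are evaluated at $\eta$. By Schauder theory, $q\in C^{2,1/2}$ depends smoothly on $(\eta,v)\in C^{2,1/2}\times C^{1,1/2}$. Hence so does $\si$. We define $\dot\si$ as the derivative of $\si$ in the direction $(v,-\nabla q-ge_d)$. It is a continuous function of $(\eta,v)\in C^{2,1/2}\times C^{2,1/2}$ with values in $C(\Gamma)$.

A \emph{$W^{3,\infty}$ solution} is a solution of \eqref{lag} with $J>0$, $\eta,v\in L^\infty_tW^{3,\infty}$ and $q\in L^\infty_tH^1$. We do not require $\eta$ to be injective. For such a solution \eqref{press} holds, so $v_t$ is bounded in $C^{1,1/2}$. By interpolation, $(\eta,v)$ is continuous in time with values in $C^{2,1/2}$. Therefore $\si$ is $C^1$ in time and $\si_t=\dot\si$.

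The only result on \eqref{euler} that we quote is local existence.

\begin{thm}\label{lwp}
Every stable state is the value at $t=0$ of a $C^\infty$ solution of \eqref{lag} on some interval $(-\delta,\delta)$.
\end{thm}

For the drop, see \cite{Li} when the domain is diffeomorphic to a ball, and Theorem 1.3 and the continuation criterion of \cite{IPTT} in general. For the ocean, this is the smooth case of the theory in \cite{La13,ABZ}. Periodic data are covered by \cite{ABZ}, and the usual tame estimates \cite{La13,dP} make the time of existence independent of the Sobolev index.

\subsection{The scenario suggested by rotating spheroids}\label{sph}

We recall a family of exact solutions due to Dirichlet; see \cite{Si}. Let $D$ be the unit ball of $\R^3$ and
$$\eta=A(t)y,\qquad A=\operatorname{diag}(rR_\vartheta,r^{-2}),\qquad q=\tfrac12\Lambda(t)(1-|y|^2),$$
where $R_\vartheta$ is a plane rotation. Then \eqref{lag} reads $A''=\Lambda A^{-T}$. This is the geodesic equation of $SL(3)$ with the Euclidean metric, so its solutions are global. The quantities $L=r^2\vartheta'$ and $|A'|^2$ are conserved. Take $r(0)=1$, $r'(0)=-1$ and $\vartheta(0)=0$, that is,
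\begin{equation}\label{uL}
u_L(x)=(-x_1-Lx_2,\,-x_2+Lx_1,\,2x_3).
\end{equation}
Then $\si=\Lambda|A^{-T}y|$, and \eqref{press} and conservation of $|A'|^2$ give
$$\Lambda=\frac{2\,(3(rr')^2-L^2)}{2r^2+r^8},\qquad (rr')^2=\frac{r^6\big((3+L^2)r^2-L^2\big)}{r^6+2}.$$
Let $0<L<\sqrt3$. The last expression equals $1$ at $r=1$, vanishes at some $r\in(0,1)$, and has positive derivative in between. Hence $\Lambda$ starts positive and reaches zero in finite time, with $\Lambda'<0$. So $(D,u_L)\in\U$, although this particular solution continues. Letting $L\to0$ and using Theorems \ref{main1} and \ref{main2}, we obtain:

\begin{cor}\label{ball}
The unit ball of $\R^3$ with the irrotational velocity $(-x_1,-x_2,2x_3)$ has $\si\equiv2$ and launches a global stable solution. It is a $C^\infty$ limit of data in $\U$ whose solutions have no $W^{3,\infty}$ continuation beyond $T$.
\end{cor}

\section{Energy estimates with no lower bound for $\si$}

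High derivatives of a solution and differences of two solutions satisfy the same linear system. We begin with two identities for it. On $\pa D$ we put $\beta=n^in^j\nabla_iv^j$.

\begin{lemma}\label{ident}
Let $(\eta,v)$ be a $W^{3,\infty}$ solution, and let $\xi,w,\theta$ be regular enough to integrate by parts. Suppose that
\begin{equation}\label{lin}
\xi_t=w+\xi\cdot\nabla v,\qquad w_t+\nabla\theta=F,\qquad \theta|_\Gamma=\si\,\xi\cdot n .
\end{equation}
Put $Q=\int_\Gamma\si(\xi\cdot n)^2dS$. Then
\begin{align}
\frac d{dt}\big(\|w\|^2+Q\big)&=\int_\Gamma(\si_t+\beta\si)(\xi\cdot n)^2dS+2(F,w)+2(\theta,\dv w)-2\int_\Sigma\theta\,w\cdot n\,dS,\label{en}\\
\frac d{dt}(\xi,w)&=\|w\|^2-Q+(\xi\cdot\nabla v,w)+(F,\xi)+(\theta,\dv\xi)-\int_\Sigma\theta\,\xi\cdot n\,dS.\label{vir}
\end{align}
\end{lemma}

Proof: Since $\dv v=0$, we have $\pa_t(n_i\,dS)=-\nabla_iv^jn_j\,dS$ and $\pa_t\,dS=-\beta\,dS$. Together with the first equation in \eqref{lin}, this gives
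\begin{equation}\label{flux}
\pa_t(\xi\cdot n)=w\cdot n+\beta\,\xi\cdot n\qquad\text{on }\pa D.
\end{equation}
Hence $Q'=\int_\Gamma(\si_t+\beta\si)(\xi\cdot n)^2dS+2\int_\Gamma\theta\,w\cdot n\,dS$. To conclude, multiply the second equation in \eqref{lin} by $w$, respectively by $\xi$, and integrate by parts. \qed

Fix finitely many smooth vector fields $Z_j$ on $\overline D$ that are tangent to $\pa D$. We choose them to span $\R^d$ at interior points and, near $\pa D$, to include a spanning set for the hypersurfaces parallel to $\pa D$. Let $m\geq m_0:=d+6$. For each product $Z^\alpha$ of $m$ of these fields, set
$$\xi_\alpha=Z^\alpha\eta,\qquad w_\alpha=Z^\alpha v-\xi_\alpha\cdot\nabla v,\qquad\theta_\alpha=Z^\alpha q-\xi_\alpha\cdot\nabla q,$$
and define
$$E_m=1+\|\eta\|_m^2+\|\omega\|_{m-1}^2+\sum_\alpha\Big(\|w_\alpha\|^2+\int_\Gamma\si(\xi_\alpha\cdot n)^2dS\Big).$$

\begin{lemma}\label{high}
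For a smooth solution with $\si\geq0$,
$$C^{-1}\|(\eta,v)\|_m^2\leq E_m\leq C\big(1+\|(\eta,v)\|_{m+1}^2\big),$$
$$\Big|E_m'-\sum_\alpha\int_\Gamma\si_t(\xi_\alpha\cdot n)^2dS\Big|\leq CE_m,$$
where $C$ depends only on $m$ and on upper bounds for $\|(\eta,v)\|_{m-1}$ and $1/J$.
\end{lemma}

Proof: Let $\N=1+\|(\eta,v)\|_m$. The standard elliptic estimates for \eqref{press} give $\|q\|_{m-1}\leq C$ and $\|q\|_m\leq C\N$. Derivatives of $\eta,v,q$ of order at most $m/2+1$ are bounded by $C$, by Sobolev's inequality. In each product that arises below, at most one factor has higher order. So every such product with no factor of order $m+1$ is bounded in $L^2$ by $C\N$. We write $R$ for sums of such products.

We first bound $v$. Near $\pa D$, let $\pa_\nu$ be the normal derivative in the labels. We know that $\dv v=0$ and that the curl of $v$ is $(\pa\eta)^{-T}\omega(\pa\eta)^{-1}$. These relations express $\pa_\nu v$ as a linear combination of $\omega$ and the $Z_jv$, with coefficients that are smooth functions of $(y,\pa\eta)$. Differentiate this expression $m-1$ times and use induction on the number of normal derivatives. The result is
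$$\|v\|_m\leq C\Big(1+\|\eta\|_m+\|\omega\|_{m-1}+\sum_\alpha\|Z^\alpha v\|\Big).$$
Thus $\N^2\leq CE_m$. The upper bound for $E_m$ follows from the trace theorem.

For $f=q$ or $f=v^j$, the terms of order $m+1$ in $Z^\alpha\nabla_if$ are $\nabla_iZ^\alpha f-\nabla_i\xi_\alpha\cdot\nabla f$. Hence
$$Z^\alpha\nabla f=\nabla(Z^\alpha f-\xi_\alpha\cdot\nabla f)+R .$$
Applying $Z^\alpha$ to \eqref{lag}, we find that $(\xi_\alpha,w_\alpha,\theta_\alpha)$ solves \eqref{lin} with $F=R$ and $\dv w_\alpha=R$. The boundary condition holds because $Z^\alpha q=0$ and $\nabla q=-\si n$ on $\Gamma$. Also $\|\theta_\alpha\|+\|w_\alpha\|\leq C\N$.

It remains to treat the bottom. There $Z^\alpha(h(\eta))=0$, which expresses $\xi_\alpha\cdot n$ through derivatives of $\eta$ of order at most $m-1$. By \eqref{flux}, $w_\alpha\cdot n$ is then the trace of a function whose $H^1$ norm is at most $C\N$. Since the $Z_j$ are tangent to $\Sigma$, we have $\|\theta_\alpha\|_{H^{-1/2}(\Sigma)}\leq C\N$. So the last three terms of \eqref{en} are $O(\N^2)$.

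Finally, $|\beta\si|\leq C\si$, $\omega_t=0$ and $|\frac d{dt}\|\eta\|_m^2|\leq2\N^2$. \qed

Now let $(\eta,v)$ and $(\tilde\eta,\tilde v)$ be two $W^{3,\infty}$ solutions. The quantities $\nabla,n,\si,\beta$ refer to the first one. We set
$$\xi=\tilde\eta-\eta,\qquad\zeta=\tilde v-v,\qquad w=\zeta-\xi\cdot\nabla v,\qquad\theta=\tilde q-q-\xi\cdot\nabla q,$$
$$N=\|\xi\|^2,\qquad K=\|w\|^2,\qquad I=(\xi,w),\qquad E=N+K+Q,$$
with $Q$ as in Lemma \ref{ident}. The next lemma makes no assumption on the sign of $\si$.

\begin{lemma}\label{diff}
With $C$ depending only on the $W^{3,\infty}$ norms of the two solutions and on lower bounds for their Jacobians,
\begin{equation}\label{dE}
|N'-2I|\leq CN,\qquad\Big|E'-\int_\Gamma(\si_t+\beta\si)(\xi\cdot n)^2dS\Big|\leq C(N+K).
\end{equation}
If $\tilde J=J$, then also
\begin{equation}\label{dI}
\|\dv\xi\|\leq C\sqrt N,\qquad|I'-K+Q|\leq C\sqrt{N(N+K)} .
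\end{equation}
\end{lemma}

Proof: Let $M$ be the matrix $(\nabla_i\xi^j)$. The chain rule gives $\nabla=(\mathrm{Id}+M)\tilde\nabla$, where $\tilde\nabla$ is the gradient associated with $\tilde\eta$. Hence $(\mathrm{Id}+M)(\tilde v_t+ge_d)=-\nabla\tilde q$. Subtracting the equation for $v$, we get
$$(\mathrm{Id}+M)\zeta_t+\nabla\theta=-(\xi\cdot\nabla)\nabla q .$$
So \eqref{lin} holds with
$$|F|\leq C\big(|\xi|+|w|+|\nabla\xi||\zeta_t|\big).$$
Next expand $\tr\big((\mathrm{Id}+M)^{-1}\nabla\tilde v\big)=0$ and use $\dv(\xi\cdot\nabla v)=\tr(M\nabla v)$. This yields
$$|\dv w|\leq C|\nabla\xi|\big(|\nabla\xi|+|\nabla\zeta|\big).$$
If $\tilde J=J$, then $\det(\mathrm{Id}+M)=1$, and so $|\dv\xi|\leq C|\nabla\xi|^2$. On $\Sigma$, Taylor's formula for $h(\eta+\xi)=0$, its time derivative and \eqref{flux} give
$$|\xi\cdot n|\leq C|\xi|^2,\qquad|w\cdot n|\leq C|\xi|\big(|\xi|+|\zeta|\big).$$

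Put $Y_0=\|\xi\|_{W^{1,3}}$ and $Y=Y_0+\|\zeta\|_{W^{1,3}}$. Write the two problems \eqref{press} in divergence form on $D$ and subtract them. The $W^{1,3}$ estimate for equations with Lipschitz coefficients gives $\|\tilde q-q\|_{W^{1,3}}\leq CY$. Therefore
$$\|\theta\|_{W^{1,3}}+\|\zeta_t\|_{L^3}\leq CY .$$
By H\"older's inequality and the trace theorem, the nonlinear error terms are at most $CY^3$ in \eqref{en} and at most $CY_0^2Y$ in \eqref{vir}. The Gagliardo-Nirenberg inequality
$$\|f\|_{W^{1,3}}\leq C\|f\|_{L^2}^{2/3}\|f\|_{W^{3,\infty}}^{1/3}$$
shows that $Y_0^3\leq CN$ and $Y^3\leq C(N+K)$. In particular $Y_0^2Y\leq C\sqrt{N(N+K)}$. The linear error terms obey the same bounds. Lastly, $\|\nabla\xi\|_{L^4}^2\leq C\|\xi\|\,\|\xi\|_{W^{2,\infty}}$ gives the estimate for $\dv\xi$. \qed

By \eqref{dE} and Gronwall's inequality, stable solutions are uniquely determined by their data.

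\section{Up to the first zero of $\si$}

\begin{prop}\label{near}
Let $(\eta_*,v_*)$ be critical. There are $\ep_*,C>0$ such that every stable state at distance $\ep\leq\ep_*$ from $(\eta_*,v_*)$ in $H^{m_0+1}$ belongs to $\U$, with $T\leq C\ep$.
\end{prop}

Proof: By compactness of $\Gamma$ and continuity of $\si$ and $\dot\si$, there are $\rho,c_*>0$ such that
\begin{equation}\label{trans}
\dot\si\leq-c_*\quad\text{wherever}\quad\si\leq c_*,
\end{equation}
for all states in the $H^{m_0-1}$ ball of radius $\rho$ about $(\eta_*,v_*)$. We take $\rho$ so small that, on the closed ball, $\eta$ is an embedding and (in the ocean) the surface is a graph. For stable states in the ball, \eqref{trans} gives $\dot\si\leq C\si$ with a uniform constant.

Let $[0,T)$ be the maximal interval on which the solution is smooth and stable and stays in the ball. At a label where the Rayleigh-Taylor function of $(\eta_*,v_*)$ vanishes, we have $\si(0)\leq C\ep$. There $\si$ decreases at rate at least $c_*$. Hence $T\leq C\ep$.

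Lemma \ref{high} gives $E_{m_0}'\leq CE_{m_0}$, so $E_{m_0}\leq C$. Thus $\|(\eta_t,v_t)\|_{m_0-1}\leq C$, and for small $\ep$ the solution stays in the ball of radius $\rho/2$. By induction on $m$, Lemma \ref{high} bounds every Sobolev norm on $[0,T)$. So the solution extends smoothly to $t=T$. If it were stable at that time, Theorem \ref{lwp} would contradict the maximality of $T$. By \eqref{trans}, it is critical. \qed

We also need to know how fast perturbations can grow, forwards or backwards in time, when we stop shortly before $T$.

\begin{lemma}\label{stab}
Let $(\eta,v)$ be the solution with a given datum in $\U$, and let $m\geq m_0$. There is $L$ with the following property. Let $0<\tau<\min(T,1/2)$ and $t_*\in\{0,T-\tau\}$. Take a state at distance $\ep$ from $(\eta,v)(t_*)$ in $H^{m+1}$, where $\ep^{1/m}\leq\tau^L$. Then this state is the value at $t_*$ of a smooth stable solution $(\tilde\eta,\tilde v)$ on $[0,T-\tau]$, and
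$$\sup_{[0,T-\tau]}\|(\tilde\eta-\eta,\tilde v-v)\|_{m-1}\leq\tau^{-L}\ep^{1/m}.$$
\end{lemma}

Proof: By \eqref{trans} near $t=T$, and by compactness away from $T$, we have $\si\geq c(T-t)$ on $[0,T]$. Fix a small $\rho>0$, and consider the maximal interval around $t_*$ in $[0,T-\tau]$ on which the new solution is smooth and within $\rho\tau$ of $(\eta,v)$ in $H^{m-1}$.

On this interval $\tilde\eta$ is an embedding, the surface is a graph in the ocean case, and $\tilde\si\geq c(T-t)/2$. Since $\si_t$ and $\tilde\si_t$ are bounded,
$$|\si_t|\leq\frac{C\si}{T-t},\qquad|\tilde\si_t|\leq\frac{C\tilde\si}{T-t}.$$
Lemmas \ref{high} and \ref{diff} now give $|\tilde E_m'|\leq C\tilde E_m/(T-t)$ and $|E'|\leq CE/(T-t)$. Integrating from $t_*$,
$$\|(\tilde\eta,\tilde v)\|_m\leq\tau^{-C},\qquad\|(\xi,\zeta)\|_0\leq\tau^{-C}\ep .$$
By interpolation, $\|(\xi,\zeta)\|_{m-1}\leq\tau^{-L'}\ep^{1/m}$, where $L'$ is independent of $\tau$ and $\ep$. For $L\geq L'$ large, this is less than $\rho\tau/2$. The higher norms stay finite, by induction in Lemma \ref{high}. Theorem \ref{lwp} then shows that the interval is all of $[0,T-\tau]$. \qed

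We can now prove the first assertion of Theorem \ref{main1}. Given a datum in $\U$, choose $\tau$ so small that the state at time $T-\tau$ is close in $H^{m_0+1}$ to the critical state at time $T$. Apply Lemma \ref{stab} with $m=m_0+2$ and $t_*=0$. Data that are sufficiently close in $H^{m_0+3}=H^{d+9}$ reach, at time $T-\tau$, stable states to which Proposition \ref{near} applies. So these data lie in $\U$, and their breakdown times differ from $T$ by $O(\tau)$.

\section{From a stable state to a critical state}

By Proposition \ref{near}, it remains to find critical states that are limits of stable ones. In this section we use Eulerian variables. Let $\dot p=p_t+u\cdot\nabla p$. Differentiating $-\Delta p=\pa_i\pa_j(u^iu^j)$ in time and using \eqref{euler}, we find
\begin{equation}\label{pdot}
-\Delta\dot p=\Phi:=-\pa_{ijk}(u^iu^ju^k)-2\pa_{ij}(u^i\pa_jp)-\Delta(u\cdot\nabla p).
\end{equation}
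On the free surface,
\begin{equation}\label{sdot}
\dot p=0,\qquad\dot\si=-\pa_n\dot p-\beta\si .
\end{equation}
On the bottom, differentiating the last condition of \eqref{press} along the flow gives
\begin{equation}\label{bdot}
\nabla h\cdot\nabla\dot p=-\nabla^3b(u',u',u')+\mathcal L\,\nabla p,
\end{equation}
where the coefficient $\mathcal L$ is a smooth function of $(x,u,\nabla u)$. These formulas hold for stable states, and by continuity for their limits.

\subsection{The ocean}

If $b$ is constant, then $p$ is superharmonic, vanishes on the free surface, and has outer normal derivative $g>0$ on the bottom. Hopf's lemma gives $\si>0$ for every state, as in \cite{La05}. So $\U$ is empty.

Suppose that $b$ is not constant. We shall use a thin layer of fluid that is about to lift off the bottom.

On some coordinate circle $b$ is not constant. Its second derivative along that circle has mean zero and is not identically zero, so at some point it is negative and has nonzero derivative. Therefore there are $x_0'$ and $X_0\in\R^{d-1}$ with
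$$\nabla^2b(x_0')(X_0,X_0)=-g,\qquad\nabla^3b(x_0')(X_0,X_0,X_0)<0 .$$
The surface gradient of a function $\psi(x')$ on the bottom has horizontal part $X=G^{-1}\nabla\psi$, where $G=\mathrm{Id}+\nabla b\otimes\nabla b$. We take
$$\psi=\lambda\,\chi_1\Big(\frac{G(x_0')X_0\cdot(x'-x_0')}{\lambda}\Big)\,\chi_2\Big(\frac{x'-x_0'}{\sqrt\lambda}\Big),$$
where $\chi_1,\chi_2\in C_c^\infty$ satisfy $-\frac12\leq\chi_1'\leq1=\chi_1'(0)$ and $0\leq\chi_2\leq1=\chi_2(0)$. Then $X=\chi_1'\chi_2X_0+O(\sqrt\lambda)$. For $0\leq s\leq3/2$,
$$f_s:=g+\nabla^2b(sX,sX)=g\big(1-(s\chi_1'\chi_2)^2\big)+O(\sqrt\lambda).$$
Since $s\chi_1'\chi_2\geq-3/4$, the function $f_s$ can be small only where $(x',sX)$ is close to $(x_0',X_0)$. We can thus fix $\lambda$ and $c>0$ so that $f_0=g$, $f_{3/2}(x_0')<0$, and
\begin{equation}\label{lift}
\nabla^3b(sX,sX,sX)\leq-c\quad\text{wherever}\quad|f_s|\leq c .
\end{equation}

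Let $\nu=\nabla h/|\nabla h|$ and
$$\Omega_\delta=\{x+r\nu(x):\ x\in\Sigma,\ 0<r<\delta\}.$$
For small $\delta$, its top is a graph, with normal $\nu(x)$ at the point $x+\delta\nu(x)$. Let $u=\nabla\phi$, where $\phi$ is harmonic, $\pa_\nu\phi=0$ on the bottom, and $\phi(x+\delta\nu(x))=s\psi(x')$.

Consider the Poisson equation in $\Omega_\delta$ with Dirichlet data $f_1$ on the top and Neumann data $f_2$ on the bottom. If all the data are bounded in every $C^j$, uniformly in $\delta$, then so is the solution. Indeed, subtracting $f_1(x)+(r-\delta)f_2(x)$ reduces us to zero boundary data. The energy estimate, applied successively to derivatives in $x\in\Sigma$, bounds their gradients in $L^2(\delta^{-1}dx\,dr)$. The equation then bounds the higher derivatives in $r$. Sobolev's inequality in the variables $(x,r/\delta)$ turns these bounds into pointwise ones.

We apply this in turn to $\phi$, $p$ and $\dot p$. Their gradients therefore change by $O(\delta)$ across the layer. In particular $u'=sX+O(\delta)$ on the bottom, and \eqref{press} gives
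$$\si=\nu_df_s+O(\delta).$$
So for small $\delta$ the state with $s=0$ is stable, and the state with $s=3/2$ is not. Let $s_*$ be the first value of $s$ for which $\min\si=0$.

At a zero of $\si$ we have $\nabla p=0$. At the bottom point beneath it, $\nabla p=O(\delta)$ and $f_{s_*}=O(\delta)$. By \eqref{sdot}, \eqref{bdot} and \eqref{lift},
$$\dot\si=\nu_d\nabla^3b(s_*X,s_*X,s_*X)+O(\delta)<0$$
for small $\delta$. Thus the state with $s=s_*$ is critical, and those with $s$ slightly less than $s_*$ belong to $\U$. This proves part 1 of Theorem \ref{main1}.

\subsection{The drop}

Fix $\Omega$, and let $P(x,z)$, with $x\in\pa\Omega$ and $z\in\Omega$, be its Poisson kernel. Derivatives of $P$ are taken in $z$. For a divergence-free $u$,
$$\si[u](x)=\int_\Omega P\,\tr(\nabla u)^2dz,\qquad B[u](x):=\int_\Omega P\,\Phi\,dz .$$
By \eqref{pdot} and \eqref{sdot}, $\dot\si=B$ at the zeros of $\si$.

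For a divergence-free $V\in C_c^\infty(\R^d)$ with $\|V\|_{L^2}=1$, let $p_V=(-\Delta)^{-1}\tr(\nabla V)^2$ be its pressure in the whole space, and put
$$\mathcal R_{ij}(V)=\int V^iV^j,\qquad\mathcal M_{ij}(V)=\int p_V(\pa_iV^j+\pa_jV^i).$$
The matrix $\mathcal M$ is symmetric and traceless. It is the time derivative of $\mathcal R$ under the Euler flow in $\R^d$, a quantity that also governs the far field of the velocity \cite{DS}.

\begin{lemma}\label{conc}
Fix $z_0\in\Omega$ and $|\mu|\leq1$, and let $U=\mu\lambda^{-d/2}V((z-z_0)/\lambda)$. As $\lambda\to0$,
\begin{align*}
\si[u+U]&=\si[u]+\mu^2\mathcal R(V):\nabla^2P(x,z_0)+o(1),\\
B[u+U]&=\mu^3\lambda^{-d/2-1}\mathcal M(V):\nabla^2P(x,z_0)+O(\lambda^{-d/2}),
\end{align*}
uniformly in $x$, in $\mu$, and for $u$ in a bounded subset of $C^\infty(\overline\Omega)$.
\end{lemma}

Proof: Put $\hat u=u+U$. The source term of the pressure changes by $\pa_{ij}(2u^iU^j+U^iU^j)$. We integrate by parts and use $\|U\|_{L^1}\to0$ to get the first formula. The same argument with Green's function shows that the pressure $\hat p$ of $\hat u$ is bounded in every $C^j$ away from $z_0$.

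Let $\chi\in C_c^\infty(\Omega)$ equal $1$ near $z_0$. Since $\Delta(\chi P)=0$ near $z_0$,
$$B[\hat u]=\int\pa_{ijk}(\chi P)\,\hat u^i\hat u^j\hat u^k-2\int\pa_{ij}(\chi P)\,\hat u^i\pa_j\hat p+O(1).$$
The first integral is $O(\lambda^{-d/2})$. For the second, write
$$\hat p=p_1+p_2,\qquad p_2=\mu^2\lambda^{-d}p_V\big((z-z_0)/\lambda\big).$$
Then $-\Delta p_1=\tr(\nabla u)^2+2\pa_j(U^i\pa_iu^j)$. The boundary values of $p_1$ are bounded in $C^2$, because $\nabla^jp_V=O(|z|^{-d-j})$. So $\|\nabla p_1\|_{L^2}=O(1)$, and $p_1$ contributes $O(1)$.

The term with $u^i\pa_jp_2$ is $O(\lambda^{-d/2})$ after an integration by parts, since $\|p_2\|_{L^2}=O(\lambda^{-d/2})$. The remaining term is
$$-2\mu^3\lambda^{-d/2-1}\int\pa_{ij}P(x,z_0+\lambda z)\,V^i\pa_jp_V\,dz,$$
which has the stated expansion. \qed

\begin{lemma}\label{triad}
If $H\neq0$ is symmetric and traceless, there is $V$ with $\mathcal M(V):H<0$. For every unit vector $e$ there is $V$ with $\mathcal R(V)$ as close to $e\otimes e$ as we wish.
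\end{lemma}

Proof: Consider $V=(-\pa_2\psi,\pa_1\psi,0,\dots,0)$, ignoring the normalization. Then
$$-\Delta p_V=2(\psi_{12}^2-\psi_{11}\psi_{22}),\qquad\mathcal M_{11}-\mathcal M_{22}=-4\int p_V\psi_{12}.$$
After symmetrization, the last quantity is a nonzero constant times
$$\int_{k+l+m=0}(k_1l_2-k_2l_1)^2\Big(\frac{k_1k_2}{|k|^2}+\frac{l_1l_2}{|l|^2}+\frac{m_1m_2}{|m|^2}\Big)\hat\psi(k)\hat\psi(l)\hat\psi(m).$$
The symbol equals $1/2$ at all permutations of $\pm(e_1,e_2,-e_1-e_2)$. So the integral is positive if $\hat\psi\geq0$ is smooth, even and concentrated near the six points $\pm e_1$, $\pm e_2$, $\pm(e_1+e_2)$. By density, $\mathcal M(V)\neq0$ for some $\psi\in C_c^\infty$.

Orthogonal maps act irreducibly on symmetric traceless matrices, so some orthogonal image of $V$ has $\mathcal M(V):H\neq0$. Replacing $V$ by $-V$ changes the sign.

For the second assertion, use $\psi(z_1,\ell z_2,z_3,\dots)$ with $\ell\to\infty$, normalize, and rotate. \qed

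Now let $u_0$ be stable, with $0<\si_-\leq\si[u_0]\leq\si_+$. We add two small vortices. One lies near the boundary and lowers $\si$. The other lies deeper and fixes the sign of $\dot\si$.

Fix $x_0\in\pa\Omega$. The harmonic function $P(x_0,\cdot)$ is unbounded near $x_0$, and hence so is its Hessian. Choose $z_0$ with $\nabla^2P(x_0,z_0)\neq0$. By Lemma \ref{triad}, there are $V$, $c>0$ and a neighborhood $O$ of $x_0$ in $\pa\Omega$ such that
$$\mathcal M(V):\nabla^2P(x,z_0)\leq-c\qquad\text{for }x\in O.$$
The Hessian $\nabla^2P(x,z)$ is bounded for $x\notin O$ and $z$ near $x_0$. Fix $0<\mu<\min(1,\ep/2)$ so small that $\mu^2|\nabla^2P|<\si_-/4$ on that set, and also at $z=z_0$ for all $x$.

As $\nabla^2P(x_0,\cdot)$ is traceless and unbounded near $x_0$, its least eigenvalue is not bounded below there. By Lemma \ref{triad}, we can choose $z_1$ near $x_0$ and a field $W$ with
$$\mu^2\mathcal R(W):\nabla^2P(x_0,z_1)<-3\si_+ .$$
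Let $U_1$ be obtained by concentrating $W$ at $z_1$ as in Lemma \ref{conc}, with amplitude $\mu$ and at a small fixed scale. Then
$$\si[u_0+sU_1]>\si_-/2\ \text{ outside $O$ for }0\leq s\leq1,\qquad\si[u_0+U_1](x_0)<-\si_+ .$$

Next let $U_2$ be obtained by concentrating $V$ at $z_0$, with amplitude $\mu$ and at scale $\lambda$. Put $u_s=u_0+sU_1+U_2$. For small $\lambda$, Lemma \ref{conc} shows that adding $U_2$ changes $\si$ by less than $\si_-/3$, and that $B[u_s]<0$ on $O$ for all $s\in[0,1]$.

The family $u_s$ is therefore stable at $s=0$ and not stable at $s=1$, and all zeros of $\si$ lie in $O$. At the first $s_*$ for which $\min\si=0$, the state is critical. By Proposition \ref{near}, for $s$ slightly less than $s_*$ we have $(\Omega,u_s)\in\U$ and $T<\ep$. Since $\|sU_1+U_2\|_{L^2}\leq2\mu<\ep$, the proof of Theorem \ref{main1} is complete.

\section{From the loss of the sign to the loss of the solution}

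Fix a datum in $\U$, and suppose that its solution $(\eta,v)$ extends as a $W^{3,\infty}$ solution to $[0,T+\delta_0)$. We construct very small perturbations that cannot extend with a uniform bound.

Take $y_0\in\Gamma$ with $\si(T,y_0)=0$, and let $n_0=n(T,y_0)$. Choose a divergence-free field $X$ with $X(0)=n_0$ and a function $\varphi$, both smooth and supported in the unit ball, such that
\begin{equation}\label{pair}
\int_{x\cdot n_0<0}X\cdot\nabla\varphi\,dx=\int_{x\cdot n_0=0}\varphi\,X\cdot n_0\,dS>0 .
\end{equation}
For a large integer $k$, set
$$t_0=T-\frac1k,\qquad x_k=\eta(t_0,y_0),\qquad\ep=\exp(-k^{1/4}).$$
Let $\Psi$ be the time-one map of the field $\ep X(k(x-x_k))$. It preserves volume and is the identity outside $B(x_k,1/k)$. Moreover,
$$\Psi(x)-x=\ep X(k(x-x_k))+O(k\ep^2),\qquad\|\Psi-\mathrm{id}\|_{C^j}\leq C_j\ep k^j .$$

Let $\bar u$ be an extension of $u(t_0)$ across the free surface, bounded in every $C^j$ uniformly in $k$. In the ocean we take it to be the gradient of an extension of the potential. On $\tilde\Omega=\Psi(\Omega(t_0))$, let $\tilde u=\bar u+\nabla\chi$, where
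$$\Delta\chi=-\dv\bar u,\qquad\chi=0\text{ on the free surface},\qquad\pa_n\chi=0\text{ on the bottom}.$$
The function $\dv\bar u$ vanishes in $\Omega(t_0)$, and $\tilde\Omega$ lies within distance $C\ep$ of that set. Hence $\nabla\chi=O(\ep^2)$ in every $C^j$. We define a state at time $t_0$ by
\begin{equation}\label{pert}
\tilde\eta=\Psi\circ\eta(t_0),\qquad\tilde v=\tilde u\circ\tilde\eta .
\end{equation}
It has $\tilde J=J$, and at time $t_0$
\begin{equation}\label{small}
|\zeta|\leq C|\xi|+C\ep^2,\qquad\|(\xi,\zeta)\|_m\leq C_m\ep k^m .
\end{equation}

\begin{lemma}\label{grow}
Given $M_0$, for all large $k$ there is no $W^{3,\infty}$ solution on $[t_0,T+\delta_0)$ with data \eqref{pert} and $\|\tilde v\|_{W^{3,\infty}}\leq M_0$.
\end{lemma}

Proof: Suppose that there is one. We use the notation of Lemma \ref{diff}, together with
$$S=\int_\Gamma(\xi\cdot n)^2dS,\qquad N_0=N(t_0).$$
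All constants are independent of $k$.

\emph{Step 1: the data.} Let $\varphi_k(y)=\varphi\big(k(\eta(t_0,y)-x_k)\big)$. The rescaled domains $k(\Omega(t_0)-x_k)$ converge to the half-space in \eqref{pair}. So at time $t_0$,
\begin{equation}\label{data}
c\ep^2k^{-d}\leq N_0\leq C\ep^2k^{-d},\qquad(\xi,\nabla\varphi_k)\geq ck^{1-d/2}\sqrt{N_0}.
\end{equation}
By \eqref{small}, $K(t_0)\leq CN_0$. On the support of $\xi(t_0)$ we have $\si(t_0)\leq C/k$, so $Q(t_0)\leq C\ep^2k^{-d}$. Thus
$$E(t_0)+|I(t_0)|\leq CN_0 .$$

\emph{Step 2: the energy decreases.} The state at time $T$ is critical. So, for $C_1$ large, the function $\si_t+\beta\si-C_1\si$ is negative on all of $\Gamma$ at time $T$. We also take $C_1$ larger than the constant in \eqref{dE}. By continuity, there are $c>0$ and $0<\delta<\delta_0$ such that
$$\si_t+\beta\si\leq C_1\si-c\qquad\text{for }|t-T|\leq\delta .$$
Then \eqref{dE} gives $E'\leq C_1E-cS$, even where $\si$ is negative. Hence
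\begin{equation}\label{decay}
E(t)\leq CN_0-c\int_{t_0}^tS\,dt'\qquad\text{for }t_0\leq t\leq T+\delta .
\end{equation}
Since $K-Q=2K+N-E$, the estimate \eqref{dI} yields
\begin{equation}\label{conv}
I'\geq2K-E-C\sqrt{NK}-CN .
\end{equation}

\emph{Step 3: growth begins.} Let $0<\kappa<1/2$ be a small constant. Let $t_1$ be the largest time in $(t_0,t_0+k^{-1/3}]$ such that
$$\|\xi(t)-\xi(t_0)\|\leq\kappa\sqrt{N_0}\qquad\text{on }[t_0,t_1].$$
On this interval $N_0/4\leq N\leq4N_0$. We have $\|\varphi_k\|\leq Ck^{-d/2}$ and $\|\nabla\varphi_k\|\leq Ck^{1-d/2}$. So \eqref{data} and the bound for $\dv\xi$ in \eqref{dI} give
$$\int_\Gamma\varphi_k\,\xi\cdot n\,dS=(\xi,\nabla\varphi_k)+(\dv\xi,\varphi_k)\geq\big(c-C\kappa-Ck^{-1/3}\big)k^{1-d/2}\sqrt{N_0}.$$
Since $\int_\Gamma\varphi_k^2\,dS\leq Ck^{1-d}$, it follows that $S\geq ckN_0$ on $[t_0,t_1]$, once $\kappa$ is fixed small and $k$ is large.

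By \eqref{decay} and \eqref{conv}, on this interval $I'\geq K+\big(ck(t-t_0)-C\big)N_0$. Therefore
$$I(t_1)\geq\int_{t_0}^{t_1}K\,dt+ck(t_1-t_0)^2N_0-CN_0 .$$
If $t_1=t_0+k^{-1/3}$, the second term on the right is $ck^{1/3}N_0$. Otherwise, since $\xi_t=w+\xi\cdot\nabla v$,
$$\kappa\sqrt{N_0}=\|\xi(t_1)-\xi(t_0)\|\leq k^{-1/6}\Big(\int_{t_0}^{t_1}K\,dt\Big)^{1/2}+Ck^{-1/3}\sqrt{N_0},$$
and the first term is at least $ck^{1/3}N_0$. In both cases $\gamma:=I/N$ satisfies $\gamma(t_1)\geq ck^{1/3}$.

\emph{Step 4: growth persists.} By the Cauchy-Schwarz inequality we may write $K/N=\gamma^2+r^2$ with $r\geq0$. As long as $t_1\leq t\leq T+\delta$, $N\geq N_0/4$ and $\gamma\geq1$, estimate \eqref{decay} gives $E/N\leq C$. Then \eqref{conv} and \eqref{dE} give
$$\gamma'=\frac{I'}N-\gamma\frac{N'}N\geq2(\gamma^2+r^2)-C(\gamma+r+1)-2\gamma^2-C\gamma\geq-C\gamma .$$
Thus $\gamma\geq ck^{1/3}$, and $(\log N)'\geq2\gamma-C\geq ck^{1/3}$. So the conditions on $N$ and $\gamma$ persist until $T+\delta$. We conclude that
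$$N(T+\delta)\geq ck^{-d}\exp\big(c\delta k^{1/3}-2k^{1/4}\big).$$
The right side tends to infinity with $k$, whereas $N$ is bounded in terms of $M_0$. This is a contradiction. \qed

Proof of Theorem \ref{main2}: For $j\geq1$, let $\mathcal C_j$ be the set of data in $\U$ whose solution extends to a $W^{3,\infty}$ solution on $[0,T+1/j)$ with $\|v\|_{W^{3,\infty}}\leq j$. Every datum with a continuation lies in some $\mathcal C_j$. Since $\U$ is a Baire space, it suffices to show that each $\mathcal C_j$ is closed in $\U$ and has empty interior.

Take a sequence in $\mathcal C_j$ that converges in $\U$. The breakdown times converge, by Theorem \ref{main1}. The extensions are bounded in $W^{3,\infty}$, their Jacobians are bounded below, and their time derivatives are bounded in $C^{1,1/2}$. So a subsequence converges in $C^{2,1/2}$, locally uniformly in time. The limit is a $W^{3,\infty}$ solution on $[0,T+1/j)$ with the same bound. By Lemma \ref{stab}, it agrees on $[0,T)$ with the smooth solution of the limiting datum. Thus $\mathcal C_j$ is closed.

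Suppose now that some datum is interior to $\mathcal C_j$, and form the states \eqref{pert} from its solution. Apply Lemma \ref{stab} with $\tau=1/k$ and $t_*=t_0$. By \eqref{small}, for every $m$ the distance in $H^{m+1}$ is smaller than any power of $1/k$. So for large $k$ the state \eqref{pert} is reached at time $t_0$ by a smooth stable solution on $[0,t_0]$. The initial values of these solutions converge in $C^\infty$ to the given datum.

For large $k$ these initial values therefore belong to $\mathcal C_j$, and their breakdown times exceed $t_0$. Their solutions then extend to $[0,T+1/(2j))$ with $\|\tilde v\|_{W^{3,\infty}}\leq j$. This contradicts Lemma \ref{grow}. \qed

\end{document}
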